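\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[ruled, vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\pay}{pay}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Fixed Points of $\ell_\infty$-Contractions\\ with Few Queries and Little Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
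\maketitle

\begin{abstract}
We study the queries and the time needed to find an $\epsilon$-approximate fixed point of an $\ell_\infty$-contraction $f:[0,1]^d\to[0,1]^d$. The known algorithms with $\bigO(d\log\frac1\epsilon)$ or $\bigO(d^2\log\frac1\epsilon)$ queries take time exponential in $d$, while the query bounds of the recent polynomial-time algorithms have very high degree in $d$. For every fixed $\eta>0$, we give an algorithm that makes $\tilde\bigO(d^{2+\eta}\log\frac1\epsilon)$ queries and runs in quasi-polynomial time. It belongs to a trade-off that also contains an algorithm with $\tilde\bigO(d^{3/2}\log\frac1\epsilon)$ queries and time $(d\log\frac1\epsilon)^{\bigO(\sqrt d\log d)}$. A second algorithm runs in time $\poly(d)\log\frac1\epsilon\log\log\frac1\epsilon$, which is nearly optimal in $\epsilon$. Finally, we prove that deterministic algorithms need $\Omega(d\log\frac1\epsilon)$ queries when $\epsilon\le(6d)^{-4}$, matching the upper bound of Chen, Li, and Yannakakis.
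\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $f:[0,1]^d\to[0,1]^d$ satisfy $\|f(x)-f(y)\|_\infty\le\lambda\|x-y\|_\infty$ for all $x,y$. Such a map is \emph{$\lambda$-contracting} if $\lambda<1$, and \emph{non-expansive} if $\lambda=1$. We may query $f$ at points of our choice, and we want an \emph{$\epsilon$-approximate fixed point}, that is, a point $x$ with $\|x-f(x)\|_\infty\le\epsilon$. Banach's iteration~\cite{Ban} is too slow when $\lambda$ is exponentially close to $1$, as it is for the maps that arise from stochastic games~\cite{Con,Sha}. One therefore asks for bounds that do not depend on $\lambda$. Throughout, $0<\epsilon\le\frac12$, logarithms are binary, and
\[
 L=\lceil\log(1/\epsilon)\rceil+1,\qquad \Lambda=\log(2dL).
\]
The notation $\tilde\bigO$ hides powers of $\Lambda$.

One line of work keeps the number of queries small. Chen, Li, and Yannakakis~\cite{CLY25} showed that $\bigO(dL)$ queries suffice if time is unrestricted. Feodorov and Haslebacher~\cite{FH} achieved $\bigO(d^2L)$ queries in time $L^{\bigO(d\log d)}$, and Chen, Li, and Yannakakis~\cite{CLY26b} then achieved $\bigO(dL)$ queries in time $(dL)^{\bigO(d)}$.

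A second line of work keeps the time small. The bound $\bigO(L^d)$ of Shellman and Sikorski~\cite{SS} was lowered to $\bigO(L^{\lceil d/2\rceil})$ in~\cite{CLY26a}, to $L^{\bigO(\sqrt d\log d)}$ by Feodorov and Haslebacher~\cite{FH}, and to $L^{\bigO(\log^2d)}$ by Soleymani and Farina~\cite{SF}. A recursive search due to OpenAI~\cite{OAI}, explained by Fearnley~\cite{Fea}, then gave polynomial time. That search makes $\bigO(d^{60}\log\frac d\epsilon)$ queries. Comin~\cite{Com} lowered the exponent to $38.5$, the smallest value that we know of.

Thus the known algorithms with anything close to the least possible number of queries need exponential time. Our first result removes most of this gap.

\begin{theorem}
\label{thm:tradeoff}
Let $D\le\log(2d)$ be an odd positive integer. There is a deterministic algorithm that finds an $\epsilon$-approximate fixed point of a non-expansive map $f:[0,1]^d\to[0,1]^d$ with
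\[
 d^{\,2-\frac{2}{D+1}}\,L\,\Lambda^{\bigO(D)}\ \text{ queries}\qquad\text{in time}\qquad (dL)^{\bigO\left(D\,d^{2/(D+1)}\log(2d)\right)}.
\]
\end{theorem}

For $D=3$ this gives $\tilde\bigO(d^{3/2}L)$ queries. For $D=5$ it gives $\tilde\bigO(d^{5/3}L)$ queries in time $(dL)^{\bigO(d^{1/3}\log d)}$. Up to powers of $\Lambda$, this one algorithm makes fewer queries than the query-efficient algorithm of~\cite{FH}, and it is also faster than their fast algorithm. Letting $D$ grow gives quasi-polynomial time.

\begin{corollary}
\label{cor:quasi}
For every fixed $\eta\in(0,1]$, an $\epsilon$-approximate fixed point can be found deterministically with $\tilde\bigO(d^{2+\eta}L)$ queries in time $2^{\Lambda^{\bigO(1/\eta)}}$.
\end{corollary}

Our second result concerns the exponent of $L$ in the running time, which is the quantity that the second line of work set out to reduce. The polynomial-time search makes this exponent constant. According to~\cite{Com}, Fearnley's implementation takes $\bigO((d+L)^{1295})$ bit operations, and the bounds proved in~\cite{Com} itself grow with the fourth power of the precision. We show that the exponent can be taken to be $1+o(1)$.

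\begin{theorem}
\label{thm:linear}
There is a deterministic algorithm that finds an $\epsilon$-approximate fixed point of a non-expansive map $f:[0,1]^d\to[0,1]^d$ with $\poly(d)\,L$ queries in time $\poly(d)\,L\log L$.
\end{theorem}

As in~\cite{FH}, time is the number of arithmetic operations, among which we count rounding to an integer. The numbers that the algorithm of Theorem~\ref{thm:linear} creates have $\poly(d,L)$ bits. Its proof uses the polynomial-time search as a black box, whereas Theorem~\ref{thm:tradeoff} is proved from scratch.

Our last result shows that Theorem~\ref{thm:linear} is optimal in $\epsilon$ up to the factor $\log L$. It also shows that the $\bigO(dL)$ query bound of~\cite{CLY25} is tight.

\begin{theorem}
\label{thm:lower}
Let $\epsilon\le(6d)^{-4}$. Every deterministic algorithm that finds an $\epsilon$-approximate fixed point of every $(1-2\epsilon)$-contracting map $f:[0,1]^d\to[0,1]^d$ makes at least $\lfloor\frac d{24}\log\frac1\epsilon\rfloor$ queries in the worst case.
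\end{theorem}

\paragraph*{Implications for Stochastic Games}
The values of a Shapley game $G$ are the fixed point of a contraction with $\log\frac1{1-\lambda}\le\poly(|G|)$, and one query amounts to solving one matrix game per state~\cite{Sha,EPRY}. Theorem~\ref{thm:linear} therefore approximates the values within $\epsilon$ by solving $\poly(|G|)\,L$ matrix games and performing $\poly(|G|)\,L\log L$ further operations. For games that are solved exactly, such as Condon's, we do not improve on the known polynomial running times.

\paragraph*{Further Related Work}
Comin~\cite{Com} also reports faster game algorithms based on searches of Hajiaghayi and Mittal. These take $\bigO(m+n^{58.70})$ operations for mean-payoff games and $\bigO(m+n^{40}(p+1))$ for parity games with $n$ vertices, $m$ edges and $p$ priorities. Lower bounds for $\ell_\infty$-non-expansive maps in the opposite regime $d=\Omega(1/\epsilon)$ appear in~\cite{DGM}. For $\ell_p$-norms, polynomially many queries suffice for every $p$~\cite{HLSW}, and polynomial time is known for even $p$~\cite{DFZ}.

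\paragraph*{Future Work}
The result one would most like is a single algorithm with $\bigO(dL)$ queries and polynomial time. We do not obtain it. The algorithm of Corollary~\ref{cor:quasi} is not polynomial, and the polynomial in Theorem~\ref{thm:linear} has large degree. Two steps stand in the way. We enumerate all experts of a given size, which costs the quasi-polynomial factor. We also combine the levels of a recursion by a median, which doubles the depth and causes the exponent $2$.

\section{Technical Overview}
\label{sec:overview}

This section describes both algorithms and derives Theorems~\ref{thm:tradeoff} and~\ref{thm:linear} from three lemmas. Those lemmas are proved in Sections~\ref{sec:experts} to~\ref{sec:cell}. Section~\ref{sec:lower} contains the lower bound.

\subsection{Preliminaries}

We write $\|\cdot\|$ for the $\ell_\infty$-norm. A \emph{slot} is a pair $u=(i,\sigma)$ in $U=\{1,\dots,d\}\times\{-1,+1\}$, and $n=|U|=2d$. The opposite slot is $\bar u=(i,-\sigma)$. For $x\in\R^d$ we put $x_u=\sigma x_i$, so that $\|x\|=\max_{u}x_u$. Medians and signs of vectors are taken coordinatewise.

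We begin with a standard discretization, as in~\cite{CLY25,Fea}. Let $\proj$ clip each coordinate to $[0,1]$, and put
\[
 t_0=\lceil6/\epsilon\rceil,\qquad N=\lceil4(t_0+1)/\epsilon\rceil,\qquad g(x)=N(1-\tfrac\epsilon2)\,f(\proj(x/N)).
\]
Then $\log N=\bigO(L)$, and $g$ maps $\R^d$ into $[0,N]^d$.

\begin{lemma}
\label{lem:hidden}
There is a point $h\in\{0,\dots,N\}^d$ such that the following hold for all $x\in\R^d$.
\begin{enumerate}
\item[(a)] If $t\ge t_0$ and $\|x-h\|\le t$, then $\|g(x)-h\|\le t-2$.
\item[(b)] If $\|x-h\|\le t_0$, then $\proj(x/N)$ is an $\epsilon$-approximate fixed point of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $g$ is $(1-\frac\epsilon2)$-contracting. Let $x^\star\in[0,N]^d$ be its fixed point, and let $h$ be a nearest integer point. In (a) we get $\|g(x)-h\|\le(1-\frac\epsilon2)(t+\frac12)+\frac12\le t-2$. In (b), the point $z=\proj(x/N)$ satisfies $\|Nz-x^\star\|\le t_0+\frac12$. Hence $\|z-g(Nz)/N\|\le(2t_0+1)/N\le\frac\epsilon2$, and $g(Nz)/N$ is within $\frac\epsilon2$ of $f(z)$.
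\end{proof}

Each evaluation of $g$ is one query to $f$, and our algorithms halt once a queried point is an $\epsilon$-approximate fixed point. So it suffices to evaluate $g$ within distance $t_0$ of $h$. The \emph{score} of a slot $u$ at $x$ is $s_u(x)=h_u-x_u$, and $\|x-h\|$ is the largest score. The point $h$ and the scores are used only in the analysis.

Twice we will construct a non-expansive map while it is being queried. This relies on McShane's extension~\cite{McS}, which is used in a similar way in~\cite{CLY25,CLY26a}.

\begin{lemma}
\label{lem:lazy}
Let $Q\subseteq\R^d$ be an axis-parallel cube, let $b_u=\max_{x\in Q}x_u$, and let $\delta>0$. Finitely many points of $Q$ are presented one at a time. For each of them, one of the two slots of every coordinate is declared \emph{preferred}. Define the answer $F(x)$ by
\begin{equation}
\label{eq:lazy}
 F(x)_u=\min\Big\{b_u,\ x_u+\delta,\ \min_{x'\text{ earlier}}\big(F(x')_u+\|x-x'\|\big)\Big\}\qquad\text{for preferred }u.
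\end{equation}
Then $\|F(x)-x\|\le\delta$ for every presented $x$, and the answers extend to a non-expansive map $Q\to Q$.
\end{lemma}
\begin{proof}
We show by induction that the answers lie in $Q$, move points by at most $\delta$, and satisfy $\|F(x)-F(x')\|\le\|x-x'\|$. Consider the intervals $[-b_{\bar u},b_u]$, $[x_u-\delta,x_u+\delta]$, and $[F(x')_u-\|x-x'\|,F(x')_u+\|x-x'\|]$ for earlier $x'$. By the induction hypothesis and the triangle inequality, any two of them meet. Hence they all meet, and \eqref{eq:lazy} is the right endpoint of their intersection. To extend $F$, take $\min_{x'}(F(x')_i+\|x-x'\|)$ in each coordinate $i$ and clip the result to $Q$.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:tradeoff}}

The skeleton of our algorithm is that of OpenAI's search~\cite{OAI}, as presented in~\cite{Fea,Com}. From there we take the experts, the choice of proposals by convex minimization, the feedback from a recursive call, the medians, and the analysis by boosted distributions and pivots. What is new is the way in which knowledge is stored.

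In~\cite{OAI}, knowledge is stored in the weights of experts that each bet on four slots. The cost of that analysis grows exponentially with the number of slots per expert, so this number has to stay small, and each level of the recursion achieves little. Our experts bet on many slots, and their weights are discarded after each call. All that persists is an \emph{archive} $X$ of past proposals. We measure its value by a potential of total size only $\tilde\bigO(dL)$.

\paragraph{Experts and Proposals}
An \emph{expert} is a pair $e=(A,b)$ with $A\subseteq U$ and $b\in\Z^A$. At a point $x$ it has one \emph{option} of value $b_u-x_u$ for each $u\in A$, and the option to abstain, of value $0$. Let $M_e(x)$ be the largest of these values. Given feedback $v\in\{-1,0,1\}^d$, the option $u$ earns $v_u$ and abstaining earns $0$. The \emph{payoff} $\pay_e(x,v)$ is the least earning among the options of largest value.

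\begin{lemma}[\cite{OAI,Fea}]
\label{lem:balanced}
Give finitely many experts positive weights $w_e$, and let $x$ minimize $\sum_ew_eM_e$ over $[0,N]^d$. If $v=\sign(y-x)$ for some $y\in[0,N]^d$, then $\sum_ew_e\pay_e(x,v)\le0$.
\end{lemma}
\begin{proof}
For small $\alpha>0$ we have $x+\alpha v\in[0,N]^d$ and $M_e(x+\alpha v)=M_e(x)-\alpha\pay_e(x,v)$ for every $e$. The claim follows from the minimality of $x$.
\end{proof}

\paragraph{The Algorithm}
We use the parameters
\begin{gather*}
 k=\lceil4n^{2/(D+1)}\rceil,\qquad K=8k,\qquad H=8\lceil\log(2n)\rceil+2,\qquad \ell^*=\lceil\log(2N)\rceil,\\
 \kappa=\lceil\log(KH+1)\rceil,\qquad B=K(\kappa+1)+8(K+2D).
\end{gather*}
Let $r$ be the least odd integer with $r\ge CDKH\Lambda$, for a large absolute constant $C$. In particular, $r\ge16k$. Definition~\ref{def:experts} below assigns to each archive $X$ a list $\E(X)$ of experts, each with at most $K+1$ slots. We start with $X=\{0\}$. We then repeatedly call \textsc{Search} (Algorithm~\ref{alg:search}) with the empty history and evaluate $g$ at its result. These are the \emph{root calls}. The archive is shared by all calls and is never reset.

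\begin{algorithm}[ht]
\caption{\textsc{Search}$(a^1,\dots,a^j)$, a call at depth $j$ with history $a^1,\dots,a^j$}
\label{alg:search}
\DontPrintSemicolon
\lIf{$j=D$}{\Return the median of $a^1,\dots,a^D$}
Fix the list $\E(X)$ for the current $X$, and give each of its experts weight $w_e=1$\;
\For{$\tau=1,\dots,r$}{
 $x^{(\tau)}\gets$ a minimizer of $\sum_ew_eM_e$ over $[0,N]^d$\;
 $z^{(\tau)}\gets$ an integer point nearest to $x^{(\tau)}$; add $z^{(\tau)}$ to $X$\;
 $y^{(\tau)}\gets\textsc{Search}(a^1,\dots,a^j,z^{(\tau)})$\;
 $v^{(\tau)}\gets\sign\big(g(y^{(\tau)})-x^{(\tau)}\big)$\;
 $w_e\gets w_e\big(1+\frac18\pay_e(x^{(\tau)},v^{(\tau)})\big)$ for every $e$\;
}
\Return the median of $y^{(1)},\dots,y^{(r)}$\;
\end{algorithm}

\paragraph{Why It Works}
A recursive call aims to return a point good enough that the feedback is correct on the top $\Theta(1/k)$ fraction of the slots, under a suitable distribution. An expert that knows $h$ on $K$ random slots then wins in most of the rounds that matter. No expert in the list can do so, because the total weight never grows. Hence a call that misses its goal, although most of its children meet theirs, shows that these $K$ values are hard to describe from the old archive. This happens only if the new proposals come much closer to many differences $h_u-h_{u'}$ than anything in the old archive. The following two lemmas make this precise.

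\begin{lemma}
\label{lem:count}
The list $\E(X)$ has $(2dL|X|)^{\bigO(KH)}$ entries and can be generated within the same time bound.
\end{lemma}

\begin{lemma}[Progress Lemma]
\label{lem:progress}
There is a potential $\Psi(X)$, depending on $h$, that does not decrease when points are added to $X$ and satisfies $0\le\Psi(X)\le2n\ell^*(H+1)\log(2n)$. Suppose that $r>64\ln|\E(X)|$ throughout a root call. Then that call returns a point within distance $t_0$ of $h$, or it increases $\Psi$ by at least $n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $T=\lfloor2\ell^*(H+1)\log(2n)\rfloor=\bigO(L\Lambda^2)$. A root call contains at most $2r^D$ rounds in total. So during the first $T+1$ root calls we have $|X|\le1+2(T+1)r^D$. Since $K=\bigO(d)$ and $D,H=\bigO(\Lambda)$, we have $\log r=\bigO(\Lambda+\log C)$. By Lemma~\ref{lem:count}, $\ln|\E(X)|=\bigO(DKH(\Lambda+\log C))$, which is less than $r/64$ if $C$ is large enough. By Lemma~\ref{lem:progress}, one of these $T+1$ calls returns a point within distance $t_0$ of $h$, and the algorithm halts.

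Each round makes one query, so the number of queries is
\[
 \bigO(Tr^D)=k^DL\Lambda^{\bigO(D)}=d^{2D/(D+1)}L\Lambda^{\bigO(D)}.
\]
Each proposal is the solution of a linear program of size $2^{\bigO(r)}$. The total time is therefore $2^{\bigO(r)}=(dL)^{\bigO(DKH)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quasi}]
Let $c\ge1$ be a constant such that the query bound above is at most $d^2L\Lambda^{cD}$. Take the largest odd $D$ with $\Lambda^{c(D-1)}\le d^\eta$. Since $\Lambda\ge2$, we have $D\le\log(2d)$. The number of queries is at most $d^{2+\eta}L\Lambda^c$. By maximality, $\Lambda^{c(D+1)}>d^\eta$. Thus $d^{2/(D+1)}<\Lambda^{2c/\eta}$, which gives the time bound.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:linear}}

The second algorithm also learns $h$ through its pairwise differences. A \emph{form} is one of the $d^2$ linear functions $x_i-x_j$ with $i<j$ and $x_i+x_j$ with $i\le j$. For distinct slots $u,u'$, the function $x_u-x_{u'}$ is a form or the negative of one. A finite set of \emph{breakpoints} divides $\R$ into closed intervals, which we call \emph{cells}. A cell is \emph{wide} if it is bounded and has length at least $2$.

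\begin{lemma}[Cell Lemma]
\label{lem:cell}
Suppose that each form is given a set of $\bigO(d^3)$ breakpoints in $\Z+\frac12$, whose extreme elements are $\pm(2N+\frac12)$. With $\poly(d)$ queries and time, we can either find an $\epsilon$-approximate fixed point of $f$, or mark at most $2d$ wide cells per form such that $\phi(h)$ lies in a marked cell of $\phi$ for at least one form $\phi$.
\end{lemma}

The cost in this lemma does not depend on $\epsilon$, and the number of marked cells does not depend on the number of breakpoints. This allows reweighting in the style of Clarkson~\cite{Cla}.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For each form $\phi$ we keep a weight on every integer in $[-2N,2N]$, initially $1$. Let $W_\phi$ be the total weight of $\phi$, and put $m=4d^3$. The algorithm runs in phases.

In a phase, for each $\phi$ and each $j=1,\dots,m$, let $q_j$ be the least integer at which the cumulative weight reaches $jW_\phi/m$. Use the numbers $q_j\pm\frac12$ and $\pm(2N+\frac12)$ as breakpoints. A wide cell contains no $q_j$, so its weight is at most $W_\phi/m$. Apply Lemma~\ref{lem:cell}, and double the weight of every integer in a marked cell.

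A phase multiplies each $W_\phi$ by at most $1+2d/m=1+\frac1{2d^2}$. It also doubles the weight of $\phi(h)$ for at least one $\phi$. After $\tau$ complete phases, taking the product over all forms gives
\[
 2^\tau\le\prod_\phi W_\phi\le(4N+1)^{d^2}e^{\tau/2}.
\]
Since $\ln2>\frac12$, the algorithm halts after $\bigO(d^2L)$ phases.

The weights of a form are piecewise constant, and a phase adds at most $4d$ pieces. We store the pieces in a balanced search tree with subtree sums and deferred multipliers. Finding a number $q_j$ or doubling an interval then takes $\bigO(\Lambda)$ operations, so a phase takes time $\poly(d)\log L$.
\end{proof}

\section{Describing Experts from the Archive}
\label{sec:experts}

In this section we define $\Psi$ and $\E(X)$, and we show that every small piece of $h$ either has a short description or yields progress. We add a set $U_0$ of $n$ \emph{dummy slots} and put $V=U\cup U_0$. For a dummy slot $u$ we set $h_u=t_0$, and $x_u=0$ for every point $x$. Its score is always $t_0$.

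\subsection{Links and the Potential}

Let $\ell\ge0$ be an integer. Two distinct elements $u,u'\in V$ are \emph{$\ell$-linked in $X$} if $|s_u(z)-s_{u'}(z')|\le2^\ell$ for some $z,z'\in X$. In other words, $z_u-z'_{u'}$ approximates $h_u-h_{u'}$ within $2^\ell$. Let $G_\ell(X)$ be the graph on $V$ formed by these pairs. It is complete for $\ell\ge\ell^*$, because $0\in X$. We call $u,u'$ \emph{$\ell$-near in $X$} if their distance in $G_\ell(X)$ is at most $H$.

Let $\mathcal B_\ell(u,i;X)$ be the ball of radius $i$ around $u$ in $G_\ell(X)$. Define
\[
 \psi_{u,\ell}(X)=\sum_{i=0}^H\log|\mathcal B_\ell(u,i;X)|,\qquad
 \psi_u(X)=\sum_{\ell=0}^{\ell^*-1}\psi_{u,\ell}(X),\qquad
 \Psi(X)=\sum_{u\in V}\psi_u(X).
\]
Every term is non-decreasing in $X$, and $\Psi$ has the range claimed in Lemma~\ref{lem:progress}. The next lemma is a ball-growing argument in the manner of Awerbuch~\cite{Awe}.

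\begin{lemma}
\label{lem:growth}
Let $X\subseteq X'$. Suppose that $u,u'$ are not $\ell$-near in $X$ but have distance at most $2$ in $G_\ell(X')$. Then $\psi_{u,\ell}$ or $\psi_{u',\ell}$ increases by at least $\frac12$ from $X$ to $X'$.
\end{lemma}
\begin{proof}
Let $m=\lceil\log|V|\rceil$, so that $H=8m+2$, and write $\mathcal B(\cdot,i)$ for balls in $G_\ell(X)$. For a fixed center, at most $m$ even radii $i$ satisfy $|\mathcal B(\cdot,i+2)|>2|\mathcal B(\cdot,i)|$. Hence some $i\in\{0,2,\dots,4m\}$ satisfies this for neither $u$ nor $u'$. By symmetry, assume $|\mathcal B(u',i)|\ge|\mathcal B(u,i)|$. Then $|\mathcal B(u',i)|\ge\frac12|\mathcal B(u,i+2)|$.

The balls $\mathcal B(u,i+2)$ and $\mathcal B(u',i)$ are disjoint, because $2i+2\le H$. Both are contained in $\mathcal B_\ell(u,i+2;X')$. So the ball of radius $i+2$ around $u$ grows by a factor of at least $\frac32$, and $\log\frac32>\frac12$.
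\end{proof}

\subsection{The List of Experts}

A \emph{sketch} is a tree on a set $P\subseteq V$ with $|P|\le K+1$, in which each edge $uu'$ carries an integer label $\theta(u,u')=-\theta(u',u)$. We extend $\theta$ to all pairs in $P$ by summing along paths, and we regard $\theta(u,u')$ as an estimate of $h_u-h_{u'}$.

A sketch is \emph{basic} if each label is a sum of $2H$ numbers of the form $z_u$ with $z\in X$ and $u\in U$. A \emph{revision} chooses distinct $u,u'\in P$, an integer $\ell\in[0,\ell^*]$ and an integer $c\in[-KH,KH]$. It deletes one edge of the path from $u$ to $u'$, and it inserts the edge $uu'$ with label $\theta(u,u')+c\,2^\ell$.

\begin{definition}
\label{def:experts}
The list $\E(X)$ has one entry for each way of choosing a basic sketch, a sequence of at most $B$ revisions, a vertex $o\in P$ and a point $a\in X$. The entry is the expert $(P\cap U,b)$ with $b_u=\theta(u,o)+a_o$.
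\end{definition}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
There are $(2d)^{\bigO(K)}$ choices for $P$, the tree and $o$, and $|X|$ choices for $a$. There are at most $(n|X|)^{2HK}$ choices for the labels. Each revision can be made in $(dL)^{\bigO(1)}$ ways, and $B=\bigO(KH)$.
\end{proof}

\subsection{Short Descriptions or Progress}

\begin{lemma}[Description Lemma]
\label{lem:description}
Consider a call at depth less than $D$ that starts with archive $X$ and ends with archive $X'$. Let $P\subseteq V$ with $|P|\le K+1$, let $o\in P$ and $a\in X$, and put $t=s_o(a)$. Let $e^\star=(P\cap U,b)$ with $b_u=h_u-t$. Then some expert in $\E(X)$ has the same payoff as $e^\star$ in every round of the call, or
\[
 \sum_{u\in P}\big(\psi_u(X')-\psi_u(X)\big)\ge2(K+2D).
\]
\end{lemma}
\begin{proof}
For a sketch on $P$, let $\err(u,u')=|\theta(u,u')-(h_u-h_{u'})|$, which is an integer. We maintain a sketch in which each edge has a \emph{level} $\ell\in\{-1,0,\dots,\ell^*\}$. An edge of level $\ell\ge0$ has error at most $H2^\ell$, and an edge of level $-1$ has error $0$.

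\emph{The initial sketch.} Give each pair in $P$ the cost $\min\{\ell\ge0:\text{the pair is $\ell$-near in }X\}$. Take a minimum spanning tree, and use the costs as levels. An edge $uu'$ of level $\ell$ corresponds to a path of at most $H$ links. Summing the approximations along this path gives a basic label with error at most $H2^\ell$.

Let $\Gamma_\ell$ be the graph on $P$ of the pairs that are $\ell$-near in $X$, and let $c_\ell$ be its number of components. The tree has exactly $c_\ell-1$ edges of level greater than $\ell$. So its levels sum to $\mu=\sum_{\ell\ge0}(c_\ell-1)$.

\emph{Exposed pairs.} Call $u,u'\in P$ \emph{exposed} if $\err(u,u')\ge1$ and $|s_u(z)-s_{u'}(z')|\le\err(u,u')+1$ for some $z,z'\in X'$. Suppose that no pair is exposed, and let $e$ be the expert given by the current sketch, $o$ and $a$. We claim that in every round, $e$ and $e^\star$ order their options in the same way, and hence have the same payoff.

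Let $x=x^{(\tau)}$ and $z=z^{(\tau)}$. For $e^\star$, the values of two options $u,u'$ differ by $s_u(x)-s_{u'}(x)$. For $e$, this difference is changed by $\pm\err(u,u')$. If the error is not zero, then $|s_u(z)-s_{u'}(z)|>\err(u,u')+1$. Since $\|x-z\|\le\frac12$, we get $|s_u(x)-s_{u'}(x)|>\err(u,u')$, so the sign is unchanged. Likewise, option $u$ exceeds abstaining by $s_u(x)-s_o(a)$ for $e^\star$, and this number is changed by $\pm\err(u,o)$ for $e$. The same argument applies with the points $z,a\in X'$. This proves the claim.

\emph{Revisions.} Suppose that $u,u'$ are exposed, and let $\ell$ be the largest level on the path between them. Then $\ell\ge0$ and $\err(u,u')\le KH2^\ell$. As $KH2^\ell+1\le2^{\ell+\kappa}$, the pair is $(\ell+\kappa)$-linked in $X'$.

Replace an edge of level $\ell$ on this path by $uu'$, taking for $c$ an integer nearest to $(h_u-h_{u'}-\theta(u,u'))/2^\ell$. Then $|c|\le KH$. The new edge has error at most $2^{\ell-1}$, which means error $0$ if $\ell=0$. We give it level $\ell-1$, so the sum of the levels drops by one.

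If we reach a sketch without exposed pairs within $B$ revisions, the first alternative of the lemma holds. So assume that we have made $B$ revisions.

\emph{Counting merged components.} Obtain $\Gamma'_\ell$ from $\Gamma_\ell$ by adding all pairs in $P$ that are $\ell$-linked in $X'$. Let $c'_\ell$ be its number of components. Every edge of the final tree, whether initial or revised, belongs to $\Gamma'_\ell$ as soon as $\ell$ is at least its level plus $\kappa+1$. So $c'_\ell-1$ is at most the number of tree edges for which $\ell$ is smaller than that. Summing over $\ell\ge0$ gives $\sum_\ell(c'_\ell-1)\le\mu-B+K(\kappa+1)$, and therefore
\begin{equation}
\label{eq:merges}
 \sum_{\ell=0}^{\ell^*-1}(c_\ell-c'_\ell)\ge B-K(\kappa+1)=8(K+2D).
\end{equation}

Fix $\ell$, and call $u\in P$ \emph{growing} if $\psi_{u,\ell}$ increases by at least $\frac12$ from $X$ to $X'$. Choose $c_\ell-c'_\ell$ pairs that are $\ell$-linked in $X'$ and remain acyclic when the components of $\Gamma_\ell$ are contracted. These pairs and their endpoints form a forest. Two vertices of the same tree of this forest lie in different components of $\Gamma_\ell$, so they are not $\ell$-near in $X$.

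By Lemma~\ref{lem:growth}, of any two vertices at distance at most $2$ in the forest, at least one is growing. Assigning to each non-growing vertex one of its neighbors is therefore an injection into the growing vertices. The forest has at least $c_\ell-c'_\ell$ vertices, so at least $(c_\ell-c'_\ell)/2$ vertices are growing. Hence $\sum_{u\in P}\psi_{u,\ell}$ increases by at least $(c_\ell-c'_\ell)/4$. Summing over $\ell$ and using \eqref{eq:merges} gives the second alternative.
\end{proof}

\section{Analysis of the Recursion}
\label{sec:recursion}

We now prove Lemma~\ref{lem:progress}. Fix a complete run of a root call. Randomness appears only in the analysis of this fixed run. For a distribution $p$ on $U$, we write $p[s(a)>t]$ for the mass of $\{u:s_u(a)>t\}$. Scores at integer points are integers. So if $0<\alpha<1$ and $q$ is the least integer with $p[s(a)>q]\le\alpha$, then $p[s(a)\ge q]>\alpha$.

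\subsection{Targets}

A history $a^1,\dots,a^j$ determines weight functions $\omega_0,\dots,\omega_j$ on $U$, as in boosting~\cite{FS}. Let $p_i$ be $\omega_i$ normalized to total mass one. We set $\omega_0\equiv1$. For $i\ge1$, let $q_i$ be the least integer with $p_{i-1}[s(a^i)>q_i]\le1/k$. We obtain $\omega_i$ from $\omega_{i-1}$ by multiplying the weight of every slot with $s_u(a^i)>q_i$ by $k$. Each step at most doubles the total weight, and no weight decreases. Hence
\begin{equation}
\label{eq:weights}
 \sum_{u\in U}\omega_i(u)\le2^in\qquad\text{and}\qquad p_i(u)\le k^i/n.
\end{equation}

For $0<\alpha<1$, let $t(\alpha)$ be the least integer $t\ge t_0$ such that $p_{i-1}[s(a^i)>t]\le\alpha$ for all $1\le i\le j$. Put $\alpha_j=\frac{D+j}{2Dk}$, which grows from $\frac1{2k}$ at the root to $\frac1k$ at depth $D$. The \emph{target} of a call at depth $j$ is $t(\alpha_j)$. The call \emph{succeeds} if it returns a point whose distance from $h$ is at most its target, and it \emph{fails} otherwise. The target of a root call is $t_0$.

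\begin{lemma}
\label{lem:leaves}
Every call at depth $D$ succeeds.
\end{lemma}
\begin{proof}
The target $t=t(1/k)$ is at least $q_i$ for every $i$. If the median had score greater than $t$ at a slot $u$, then $s_u(a^i)>q_i$ would hold for at least $(D+1)/2$ indices $i$. This gives $\omega_D(u)\ge k^{(D+1)/2}\ge2^{D+1}n$, contradicting \eqref{eq:weights}.
\end{proof}

The gap between $\alpha_j$ and $\alpha_{j+1}$ provides many slots, called \emph{pivots}, whose scores can stand in for the target.

\begin{lemma}
\label{lem:pivots}
Consider a call at depth $j<D$ that starts with archive $X$. Put $t^+=t(\alpha_j)$ and $t^-=t(\alpha_{j+1})$. There are a point $a\in X$ and a distribution $\pi$ on $V$ such that $\pi(o)\le2Dk^j/n$ and $t^-\le s_o(a)\le t^+$ for every $o$ in the support of $\pi$.
\end{lemma}
\begin{proof}
Note that $t^-\le t^+$. If $t^-=t_0$, take $a=0$ and the uniform distribution on the dummy slots. Otherwise, the minimality of $t^-$ gives an index $i\le j$ with $p_{i-1}[s(a^i)\ge t^-]>\alpha_{j+1}$. We also have $p_{i-1}[s(a^i)>t^+]\le\alpha_j$. So the slots whose score at $a^i$ lies in $[t^-,t^+]$ have mass greater than $\frac1{2Dk}$. Take $a=a^i$, which is in $X$, and let $\pi$ be $p_{i-1}$ conditioned on these slots. The bound on $\pi$ follows from \eqref{eq:weights}.
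\end{proof}

\subsection{Proof of Lemma~\ref{lem:progress}}

We show by downward induction on $j$ that \emph{a failed call at depth $j$ increases $\Psi$ by at least $n/k^j$}. The case $j=0$ is the lemma, and the case $j=D$ is vacuous by Lemma~\ref{lem:leaves}.

Consider a failed call at depth $j<D$ that starts with archive $X$ and ends with archive $X'$. If more than $r/16\ge k$ of its children fail, then together they increase $\Psi$ by at least $k\cdot n/k^{j+1}$, and we are done. So assume that at most $r/16$ children fail. Take $t^\pm$, $a$ and $\pi$ from Lemma~\ref{lem:pivots}.

Let $q^{(\tau)}$ be the least integer with $p_j[s(z^{(\tau)})>q^{(\tau)}]\le\alpha_{j+1}$. The child in round $\tau$ has the target
\[
 t^{(\tau)}=\max(t^-,q^{(\tau)}).
\]
Draw $K$ slots independently from $p_j$ and a pivot $o$ from $\pi$, and let $P$ be the set of everything drawn. Say that round $\tau$ is \emph{missed} if no $u\in P\cap U$ has $s_u(z^{(\tau)})\ge q^{(\tau)}$. This has probability at most $(1-\frac1{2k})^K\le e^{-4}<\frac1{54}$. By Markov's inequality, with probability at least $\frac12$, at most $r/16$ rounds are missed.

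Fix such an outcome. Put $t=s_o(a)\in[t^-,t^+]$, and let $e^\star$ be the expert from Lemma~\ref{lem:description}. Its option $u$ has value $s_u(x)-t$ at $x$. Call a round \emph{clean} if it is not missed and its child succeeds. At most $r/8$ rounds are not clean.

Consider a clean round $\tau$. Some $u\in P\cap U$ has $s_u(x^{(\tau)})\ge q^{(\tau)}-\frac12$. Hence every slot $u$ that is an option of largest value satisfies
\[
 s_u(x^{(\tau)})\ge\max(t,q^{(\tau)}-\tfrac12)\ge t^{(\tau)}-\tfrac12.
\]
On the other hand, $s_u(g(y^{(\tau)}))\le t^{(\tau)}-2$ by Lemma~\ref{lem:hidden}(a). So $g(y^{(\tau)})_u>x^{(\tau)}_u$, which means that $v^{(\tau)}_u=1$. Thus $e^\star$ has nonnegative payoff. If in addition $\|y^{(\tau)}-h\|>t^+$, then $t^{(\tau)}>t^+$, and so $q^{(\tau)}\ge t+1$. In that case abstaining does not have largest value, and the payoff is $1$.

The call fails and returns the median of the points $y^{(\tau)}$. So $\|y^{(\tau)}-h\|>t^+$ in more than $r/2$ rounds. The total payoff of $e^\star$ is therefore at least $(\frac r2-\frac r8)-\frac r8=\frac r4$.

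We now use the usual argument for multiplicative weights~\cite{LW}. Since $\ln(1+\xi)\ge\xi-\xi^2$ for $|\xi|\le\frac12$, an expert of $\E(X)$ with the same payoffs would end with weight at least $e^{r/32-r/64}>|\E(X)|$. This is impossible, because by Lemma~\ref{lem:balanced} the total weight never increases. So the second alternative of Lemma~\ref{lem:description} holds for our outcome.

Write $\Delta_u=\psi_u(X')-\psi_u(X)\ge0$. We have shown that $\sum_{u\in P}\Delta_u\ge2(K+2D)$ with probability at least $\frac12$. Taking expectations, and using \eqref{eq:weights} and Lemma~\ref{lem:pivots}, we get
\[
 K+2D\le K\sum_{u\in U}p_j(u)\Delta_u+\sum_{u\in V}\pi(u)\Delta_u\le(K+2D)\,\frac{k^j}n\,\big(\Psi(X')-\Psi(X)\big).
\]
This completes the induction. \qed

\section{Locating a Cell}
\label{sec:cell}

In this section we prove Lemma~\ref{lem:cell}. We replace the breakpoints by small integers and solve a fixed point problem in the resulting small copy of space. We use two known results.

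\begin{theorem}[OpenAI~\cite{OAI}; see {\cite[Theorem~4.1]{Fea}}]
\label{thm:openai}
An $\epsilon$-approximate fixed point of a $\lambda$-contracting map $[0,1]^d\to[0,1]^d$ can be found deterministically in time polynomial in $d$, $\log\frac1\epsilon$ and $\log\frac1{1-\lambda}$.
\end{theorem}

Scaling the map by $1-\frac\epsilon2$ shows that non-expansive maps can be handled in time $\poly(d,\log\frac1\epsilon)$.

\begin{theorem}[Frank and Tardos~\cite{FT}]
\label{thm:ft}
Given $\beta\in\mathbb Q^m$ and a positive integer $R$, a strongly polynomial algorithm finds $\tilde\beta\in\Z^m$ with $\|\tilde\beta\|\le2^{4m^3}R^{m(m+2)}$ such that $\sign(c\cdot\beta)=\sign(c\cdot\tilde\beta)$ for all $c\in\Z^m$ with $\|c\|_1<R$.
\end{theorem}

\subsection{A Small Copy of the Cells}

Apply Theorem~\ref{thm:ft} to the vector of all breakpoints, with $R=2d+1$. This takes $\poly(d)$ operations and yields \emph{small breakpoints} with $\poly(d)$ bits. Their order is that of the original breakpoints, so the small cells of each form correspond to its original cells. A \emph{type} selects one cell for each form. A point \emph{realizes} the type if the value of each form lies in the selected cell.

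\begin{lemma}
\label{lem:types}
If a type is realized with the small breakpoints, then it is realized with the original ones, and a realizing point can be found in time $\poly(d)$. Moreover, there is a point $\tilde h$ that realizes the type of $h$ with the small breakpoints, such that each $\phi(\tilde h)$ has distance at least $\frac1{2d}$ from the ends of its cell.
\end{lemma}
\begin{proof}
Each constraint of a type can be written both as $x_u-x_{u'}\le\beta$ and as $x_{\bar u'}-x_{\bar u}\le\beta$, where $\pm\beta$ is a breakpoint. Represent both versions by arcs of length $\beta$ in a digraph on $U$. If the type is realized, this digraph has no negative cycle. Conversely, if it has no negative cycle, the Bellman--Ford algorithm finds numbers $\rho_u$ that satisfy all the difference constraints. Then $x_u=(\rho_u-\rho_{\bar u})/2$ defines a point that realizes the type.

A simple cycle has at most $2d$ arcs, so its length has the same sign for both sets of breakpoints. This proves the first claim.

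Each $\phi(h)$ is an integer, so it lies in the interior of a bounded cell. Hence all cycles for the type of $h$ have positive length. With the small breakpoints, their lengths are then at least $1$. Shortening each arc by $\frac1{2d}$ creates no negative cycle, which gives $\tilde h$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cell}}

Let $Z$ be one plus the largest absolute value of a small breakpoint. Then $\|\tilde h\|\le Z-1$, since each $2x_i$ is a form. Put $Q=[-Z,Z]^d$ and $\delta=\frac1{4d}$.

We run the algorithm of Theorem~\ref{thm:openai}, rescaled to $Q$, and answer its queries as follows. Given a query $\tilde x$, choose a type that $\tilde x$ realizes with the small breakpoints. Compute a point $x$ that realizes this type with the original breakpoints, and evaluate $g(x)$. If this does not end the search, then $\|x-h\|>t_0$. In each coordinate, prefer a slot $u$ with $g(x)_u\ge x_u$, and answer with $F(\tilde x)$ from Lemma~\ref{lem:lazy}.

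These answers agree with a non-expansive map. So after $\poly(d)$ time we obtain a point $\tilde y$ with $\|F(\tilde y)-\tilde y\|<\delta$, which we treat as a last query. For each slot $u$, let $\tilde x^u$ be the earliest query that satisfies
\begin{equation}
\label{eq:earliest}
 F(\tilde x^u)_u+\|\tilde y-\tilde x^u\|<\tilde y_u+\delta.
\end{equation}
It exists because $\tilde y$ qualifies. We mark all wide cells in the types chosen for these $2d$ queries.

It remains to show that some marked cell is correct. Let $u$ be a slot with $\tilde h_u-\tilde y_u=\|\tilde h-\tilde y\|$. Write $\tilde x=\tilde x^u$, and let $x$ be the corresponding point at which we evaluated $g$.

We first claim that $u$ was not preferred at $\tilde x$. Otherwise, $F(\tilde x)_u$ equals one of the three terms in \eqref{eq:lazy}. By \eqref{eq:earliest}, it is less than $\tilde y_u+\delta\le\tilde h_u+\delta<Z$, and it is also less than $\tilde x_u+\delta$. So it equals $F(\tilde x')_u+\|\tilde x-\tilde x'\|$ for an earlier query $\tilde x'$. By the triangle inequality, $\tilde x'$ then satisfies \eqref{eq:earliest} as well. This contradicts the choice of $\tilde x$.

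Hence $g(x)_u\le x_u$. By Lemma~\ref{lem:hidden}(a), $s_u(x)\le s_u(g(x))\le\|x-h\|-2$. Let $u'$ be a slot of largest score at $x$. Then $u'\ne u$ and
\begin{equation}
\label{eq:big}
 h_{u'}-h_u\ge x_{u'}-x_u+2.
\end{equation}
Next, \eqref{eq:earliest} and $F(\tilde x)_u\ge\tilde x_u-\delta$ give $\|\tilde y-\tilde x\|<\tilde y_u-\tilde x_u+2\delta$. So $\tilde h_{u'}-\tilde x_{u'}\le\|\tilde h-\tilde y\|+\|\tilde y-\tilde x\|<\tilde h_u-\tilde x_u+2\delta$, that is,
\begin{equation}
\label{eq:small}
 \tilde h_{u'}-\tilde h_u<\tilde x_{u'}-\tilde x_u+\tfrac1{2d}.
\end{equation}

Consider the form that equals $\pm(x_{u'}-x_u)$, and order its cells by increasing $x_{u'}-x_u$. By \eqref{eq:big}, the cell of $h$ is not below the cell chosen for $\tilde x$. By \eqref{eq:small} and the margin in Lemma~\ref{lem:types}, it is not above it either. So the two cells coincide. This cell is bounded, and by \eqref{eq:big} it is wide. It is therefore marked. \qed

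\section{The Lower Bound}
\label{sec:lower}

We prove Theorem~\ref{thm:lower} with an adversary that keeps a large set of candidates for the fixed point. A query can exclude nearly all candidates only if several slots tie for the largest score. When such ties are common, the adversary concedes one linear equation, and this can happen at most $d$ times.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $T=\lfloor\frac d{24}\log\frac1\epsilon\rfloor$, and assume $T\ge1$. Consider an algorithm that makes fewer than $T$ queries, and treat its output as one more query. Put
\[
 \delta=4\epsilon,\qquad m=\Big\lfloor\frac1{8\delta T}\Big\rfloor,\qquad \mu_\tau=2\delta(T+1-\tau)\quad(1\le\tau\le T).
\]
Then $2(\mu_\tau+\delta)<1/m$. We have $\epsilon^{-3/4}\ge216d^3$, and $\epsilon^{-1/8}\ge0.23\log\frac1\epsilon$ holds for every $\epsilon$. Therefore
\begin{equation}
\label{eq:m}
 m\ge\frac{3}{4\epsilon d\log(1/\epsilon)}-1\ge32d^2\epsilon^{-1/8}.
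\end{equation}

The set $Y$ of candidates starts as $\{(i-\frac12)/m:1\le i\le m\}^d$. For every candidate $y$, all differences $y_u-y_{u'}$ are multiples of $1/m$. We construct $F$ by Lemma~\ref{lem:lazy} with $Q=[0,1]^d$, and we answer a query $x$ with $(1-2\epsilon)F(x)$.

Let $x$ be the query in round $\tau$. A slot $u$ is \emph{critical} for a candidate $y$ in this round if $y_u-x_u>\|y-x\|-\mu_\tau$. Two slots $u,u'$ are \emph{equivalent} if $y_u-y_{u'}$ is constant on the current set $Y$. A candidate is \emph{tied} if it has two critical slots that are not equivalent. The adversary proceeds in two steps.

\emph{Step 1: removing ties.} Suppose that more than half of $Y$ is tied. Then some inequivalent pair $u,u'$ is critical for at least $|Y|/(8d^2)$ candidates. For all of them, $y_u-y_{u'}$ is within $\mu_\tau<\frac1{2m}$ of $x_u-x_{u'}$, so it has the same value. Replace $Y$ by these candidates, which lowers its affine dimension. Repeat until at most half of $Y$ is tied. Over all rounds, there are at most $d$ such replacements.

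\emph{Step 2: choosing preferred slots.} Set aside the tied candidates. Also set aside the candidate with $\|y-x\|<\mu_\tau+\delta$, of which there is at most one. Every remaining candidate $y$ has all its critical slots in one equivalence class, and these slots satisfy $y_u-x_u>\delta$.

In each coordinate that is constant on $Y$, prefer a slot with $y_u\ge x_u$. The slots of the other coordinates fall into pairs of distinct, opposite classes. From each pair, prefer the class that contains the critical slots of more remaining candidates. Now replace $Y$ by the remaining candidates whose critical slots are all preferred. If $|Y|\ge4$, this keeps at least $\frac12(\frac{|Y|}2-1)\ge|Y|/8$ candidates.

By \eqref{eq:m} and $8^T\le\epsilon^{-d/8}$, we have $|Y|\ge m^d(8d^2)^{-d}8^{-T}\ge4$ at all times.

We claim that if $y$ survives round $\tau$ and $u$ is critical for $y$ in that round, then $F(x)_u=x_u+\delta$. We use induction on $\tau$. The slot $u$ is preferred, and $b_u\ge y_u>x_u+\delta$. So by \eqref{eq:lazy}, it suffices to show that $F(x')_u+\|x-x'\|\ge x_u+\delta$ for the query $x'$ of each round $\tau'<\tau$. If $u$ was critical for $y$ in round $\tau'$, then $F(x')_u=x'_u+\delta$, and the inequality is clear. Otherwise,
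\[
 F(x')_u\ge x'_u-\delta\ge y_u-\|y-x'\|+\mu_{\tau'}-\delta.
\]
Together with $\|x-x'\|\ge\|y-x'\|-\|y-x\|$, this gives
\[
 F(x')_u+\|x-x'\|\ge y_u-\|y-x\|+\mu_{\tau'}-\delta>x_u-\mu_\tau+\mu_{\tau'}-\delta\ge x_u+\delta.
\]
This proves the claim.

Every candidate has a critical slot, so $\|F(x)-x\|=\delta$ at every query $x$. Extend $F$ by Lemma~\ref{lem:lazy}, and let $f=(1-2\epsilon)F$. This map is $(1-2\epsilon)$-contracting and agrees with all our answers. At the algorithm's output $x$, it satisfies $\|f(x)-x\|\ge\delta-2\epsilon>\epsilon$.
\end{proof}

\end{document}
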